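\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Prob}[Th]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Lee--Yang zeros of vertex-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of T. D. Lee and C. N. Yang, the zeros of the partition function of the ferromagnetic Ising model lie on the unit circle. For $\Z^d$, their limiting distribution has long been expected to have a positive density below the critical temperature, and to fill a single arc above it. We prove both statements.

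On every infinite connected vertex-transitive graph with spontaneous magnetization $m^*>0$, the limiting distribution is absolutely continuous, and its density $g$ with respect to $d\theta/2\pi$ satisfies
$$m^*\leq g(\theta)\leq \frac{1}{m^*}.$$
The proof rests on a new inequality for complex external fields, which also bounds the distance between consecutive zeros of a finite graph from both sides.

For $\Z^d$ we further show that at every temperature the distribution has no atoms and its support is connected, and that the Yang--Lee edge moves continuously with the temperature. The support can be disconnected for periodic graphs that are not vertex-transitive.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with two questions about the zeros of the Ising partition function: whether their limiting distribution has a density, and what its support is.

Let $G=(V,E)$ be a finite graph on $N=v(G)$ vertices. Fix an inverse temperature $\beta>0$, put $a=e^{-2\beta}$, and let $e(S)$ be the number of edges between $S$ and $V\setminus S$. The partition function is
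$$Z(G,z)=\sum_{S\subseteq V}a^{e(S)}z^{|S|}.$$
Here $S$ is the set of minus spins, and $z=e^{-2h}$ encodes the external field $h$. Lee and Yang \cite{LY} proved that the zeros have the form $e^{i\theta_1},\dots,e^{i\theta_N}$. The uniform probability measure $\rho_G$ on the angles $\theta_j$ is the \emph{Lee--Yang measure} of $G$. Along growing boxes or tori of $\Z^d$ these measures converge to a measure $\rho_{\Z^d}$.

Lee and Yang wrote the free energy and the magnetization as integrals against a density of zeros, and this has been common practice ever since. The expected picture is supported by the series computations of Kortman and Griffiths \cite{KG}. It is recorded as an open problem in \cite{CHJR}; see also \cite{BLR}. We write $\beta_c$ for the critical inverse temperature of $\Z^d$.

\begin{Prob}\label{problem}
Let $d\geq 2$. Prove the following.\\
(a) If $\beta>\beta_c$, then $\rho_{\Z^d}$ has a density, which is positive and continuous on the whole circle.\\
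(b) If $\beta\leq\beta_c$, then $\rho_{\Z^d}$ has a density, and its support is a single arc $\{\theta_c(\beta)\leq|\theta|\leq\pi\}$. The edge $\theta_c(\beta)$ is continuous in $\beta$ and vanishes at $\beta_c$.
\end{Prob}

We prove the existence and the positivity of the density in (a), and every assertion about the support in (b). We do not prove that the density is continuous, or that it exists for $\beta\leq\beta_c$. The next two subsections state the results. Notation not explained there is collected in Section~\ref{prelim}.

\subsection{The density of the zeros}
At sufficiently low temperature, Pirogov--Sinai theory locates the zeros of a torus with great precision; this is due to Biskup, Borgs, Chayes, Kleinwaks and Koteck\'y \cite{BBCKK}. As far as we know, outside this perturbative range it was not known for any $d\geq2$ that $\rho_{\Z^d}$ is absolutely continuous, or that its support is the whole circle. Absolute continuity is not a general feature of Lee--Yang measures, since it fails for the limit of finite Cayley trees \cite{CHJR}.

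Our density bound has a precedent in matching theory, where Csikv\'ari proved the following.

\begin{Th}[Csikv\'ari \cite{Cs}]\label{csikvari}
Let $G$ be a finite $d$--regular vertex-transitive bipartite graph, $d\geq2$. Then the proportion of the zeros of its matching polynomial that lie in $[-s,s]$ is at most $\frac{2\sqrt{d-1}}{d}s$.
\end{Th}

His proof starts from the determinant
$$M(G,t)M(G-\{u,v\},t)-M(G-u,t)M(G-v,t),$$
where $M$ is the matching generating function. By an identity of Heilmann and Lieb \cite{HL}, this determinant is positive, with an explicit margin, when $uv$ is an edge of a bipartite graph. The margin bounds the one-vertex ratio $M(G-u,t)/M(G,t)$. By vertex-transitivity this ratio is a Stieltjes transform of the distribution of the zeros. The resulting estimate does not depend on the size of $G$, so it passes to Benjamini--Schramm limits.

This argument uses positive weights, and so it controls the zeros near a single point. We seek a similar estimate at every point of the Lee--Yang circle. For that, the one-vertex ratio and the two-vertex determinant must be controlled at complex weights. Give each vertex $w$ its own variable $z_w$, and let $|z|=(|z_w|)_{w\in V}$.

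\begin{Th}\label{inequality}
Let $G$ be a finite graph, and suppose that $|z_w|<1$ for all $w$. Then the magnetization of every vertex $v$ satisfies
$$\la\sigma_v\ra_{|z|}\leq \re\la\sigma_v\ra_z\leq|\la\sigma_v\ra_z|\leq\frac{1}{\la\sigma_v\ra_{|z|}}.$$
\end{Th}

The Lee--Yang theorem amounts to the weaker inequality $\re\la\sigma_v\ra_z\geq0$. The closest relative of Theorem~\ref{inequality} that we know is the inequality of Ding, Song and Sun \cite{DSS}: among real external fields, the zero field maximizes the influence of the boundary. We borrow the scheme of their induction, in which an intermediate field at one vertex is reduced to the fields $0$ and $\infty$.

An infinite connected vertex-transitive graph $L$ has a Lee--Yang measure $\rho_L$ and a magnetization $m(L,z)$; see Section~\ref{measure}. Its spontaneous magnetization is $m^*=\lim_{r\nearrow1}m(L,r)$. Our main result is the following.

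\begin{Th}\label{density}
Let $L$ be an infinite connected vertex-transitive graph, and let $\beta>0$.\\
(a) If $m^*>0$, then $d\rho_L=g(\theta)\frac{d\theta}{2\pi}$, where
$$m^*\leq g(\theta)\leq\frac1{m^*}$$
almost everywhere. The essential infimum of $g$ equals $m^*$. In particular, this applies to $\Z^d$ for all $d\geq2$ and all $\beta>\beta_c$.\\
(b) For $\Z^d$, $d\geq2$, at $\beta=\beta_c$, we have $\rho_{\Z^d}(I)=O(|I|^{2/3})$ uniformly over arcs $I$.\\
(c) For every $\beta>0$, the measure $\rho_L$ has no atoms.
\end{Th}

There is also a version for finite graphs. Let $\tau(u,v)$ be the correlation of $\sigma_u$ and $\sigma_v$ in zero field.

\begin{Th}\label{spacing}
Let $G$ be a connected graph on $N$ vertices, and let $u\in V$. The zeros of $Z(G,z)$ are simple, and the angle $\Delta$ between any two consecutive zeros satisfies
$$\frac{2\pi}{\sum_{v}\tau(u,v)^{-1}}\leq\Delta\leq\frac{2\pi}{\sum_v\tau(u,v)}.$$
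If $G$ is vertex-transitive and $\sum_v\tau(u,v)\geq\delta N$, then
$$\frac{2\pi}{N}\min\Big(\frac\delta2,\tanh\beta\Big)^{6/\delta}\leq\Delta\leq\frac{2\pi}{\delta N}.$$
\end{Th}

The simplicity of the zeros was already known; see \cite{SS}.

\subsection{The support of the zeros}
For $\beta<\beta_c$, Ott \cite{Ott} proved that the pressure is analytic at $h=0$, so the support of $\rho_{\Z^d}$ has a gap around $\theta=0$. Jiang and Newman \cite{JN} showed that the first zero of a large box converges to the edge of this gap. These results do not exclude further gaps. We show that there are none.

\begin{Th}\label{support}
Let $d\geq2$. There is a continuous function $\theta_c:(0,\infty)\to[0,\pi)$ such that
$$\supp\rho_{\Z^d}=\{\theta:\ \theta_c(\beta)\leq|\theta|\leq\pi\},$$
and $\theta_c(\beta)=0$ if and only if $\beta\geq\beta_c$. Moreover, there is a constant $c>0$, depending only on $d$, such that
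$$\rho_{\Z^d}([\theta-\delta,\theta+\delta])\geq c\left(\frac{\delta}{\log(1/\delta)}\right)^d$$
for every $\theta$ in the support and every $0<\delta\leq1/2$.
\end{Th}

As in \cite{Cs}, vertex-transitivity serves here as a perfect boundary condition. Because a torus has no exceptional vertices, many of the moments of its zeros agree \emph{exactly} with those of $\rho_{\Z^d}$. We combine this with the fact that the number of zeros between two gaps is an integer. This last step is in the spirit of the gap labelling theorems for Schr\"odinger operators. It also shows that the matching measure of $\Z^d$ is supported on an interval (Corollary~\ref{matching}).

\bigskip

Section~\ref{prelim} introduces the Lee--Yang measure of an infinite graph and proves Theorem~\ref{inequality}. Theorems~\ref{density} and \ref{spacing} are proved in Section~\ref{main}, and Theorem~\ref{support} in Section~\ref{tori}. Section~\ref{degenerate} gives examples showing that the hypotheses are needed.

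\section{Preliminaries and basic notions}\label{prelim}

All graphs are simple and locally finite, and $\D$ is the open unit disk. For a finite graph $G$ and $z=(z_w)_{w\in V}$, put
$$Z(G,z)=\sum_{S\subseteq V}a^{e(S)}\prod_{w\in S}z_w.$$
A scalar $z$ stands for the constant vector. The spins of the configuration $S$ are $\sigma_w=-1$ for $w\in S$ and $\sigma_w=1$ otherwise. The symbol $\la\cdot\ra_z$ denotes the average with the above weights, normalized by $Z(G,z)$. Thus $\tau(u,v)=\la\sigma_u\sigma_v\ra_1$. The Griffiths inequalities give
\begin{equation}\label{griffiths}
\tau(u,w)\geq\tau(u,v)\tau(v,w),\qquad \tau(u,v)\geq\tanh\beta\quad\text{if }uv\in E.
\end{equation}

\begin{Th}[Lee and Yang \cite{LY}]\label{LY}
If $z\in\D^V$, then $Z(G,z)\neq0$.
\end{Th}

For a vertex $v$, write
$$Z(G,z)=Z_v^+(z)+z_vZ_v^-(z),\qquad R_v(z)=\frac{Z_v^-(z)}{Z_v^+(z)},$$
where $Z_v^{\pm}$ do not depend on $z_v$. Then
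\begin{equation}\label{mag}
\la\sigma_v\ra_z=\frac{1-z_vR_v(z)}{1+z_vR_v(z)}.
\end{equation}

\begin{Lemma}\label{basic}
Let $G$ be a finite graph.\\
(a) We have $Z_w^+(z)=Z(G-w,z')$, where $z'_x=az_x$ if $x$ is adjacent to $w$, and $z'_x=z_x$ otherwise.\\
(b) On $\D^V$ we have $Z_v^+\neq0$ and $|R_v|\leq1$. Furthermore, $R_v(1)=1$.\\
(c) If $G$ is connected, then $Z_v^+\neq0$ on $\overline{\D}^V$.
\end{Lemma}

\begin{proof}
Part (a) is immediate from the definition. For (b), apply Theorem~\ref{LY} with $z_v=0$ to get $Z_v^+\neq0$. If $|R_v|>1$, then $z_v=-1/R_v$ gives a zero in $\D^V$. The equality $R_v(1)=1$ follows by replacing $S$ with its complement.

We prove (c) by induction on $v(G)$. By (a), $Z_v^+$ is the product of the numbers $Z(H,z')$ over the components $H$ of $G-v$. Each $H$ contains a vertex $x$ with $|z'_x|\leq a<1$. In $H$ we have $Z_x^+\neq0$ by induction, so $|R_x|\leq1$ by (b) and continuity. Hence $Z(H,z')=Z_x^+\cdot(1+z'_xR_x)\neq0$.
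\end{proof}

\subsection{Benjamini--Schramm convergence and the Lee--Yang measure}\label{measure}
The facts in this subsection are standard. They parallel the construction of the matching measure in \cite{ACFK,ACH}.

Since $Z(G,z)=\prod_j(1-ze^{-i\theta_j})$ for scalar $z$, logarithmic differentiation gives
\begin{equation}\label{herglotz}
\frac1N\sum_{v\in V}\la\sigma_v\ra_z=\int\frac{1+ze^{-i\theta}}{1-ze^{-i\theta}}\,d\rho_G(\theta)=1+2\sum_{k\geq1}z^k\int e^{-ik\theta}\,d\rho_G(\theta).
\end{equation}

\begin{Lemma}\label{local}
The coefficient of $z^k$ in $\la\sigma_v\ra_z$ has modulus at most $2$. For $k\geq1$, it is a sum over the connected sets $S\ni v$ with $|S|\leq k$. The term of $S$ depends only on $k$, $\beta$, the rooted induced graph $(G[S],v)$ and the degrees in $G$ of the vertices of $S$.
\end{Lemma}

\begin{proof}
By \eqref{mag} and Lemma~\ref{basic}, $\la\sigma_v\ra_z$ has positive real part in $\D$, and it equals $1$ at $0$. This gives the bound, by Carath\'eodory's inequality.

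Now set $z_w=0$ for all $w\notin S$. The resulting polynomial depends only on $G[S]$ and the degrees, and it factors over the components of $G[S]$. So every monomial of $\log Z(G,z)$ has a connected set of variables, and its coefficient depends only on these data. Finally, $\la\sigma_v\ra_z=1-2z_v\partial_{z_v}\log Z$.
\end{proof}

Let $L$ be an infinite connected vertex-transitive graph with a root $o$, and let $\Lambda_n$ be the subgraph induced by the ball of radius $n$ around $o$. By Lemma~\ref{local}, for each fixed vertex $v$ the magnetization $\la\sigma_v\ra_z$ in $\Lambda_n$ converges as $n\to\infty$, locally uniformly in $\D$. By transitivity the limit $m(L,z)$ does not depend on $v$. It has positive real part and $m(L,0)=1$, so the Herglotz theorem allows the following definition.

\begin{Def}
The \emph{Lee--Yang measure} of $L$ is the probability measure $\rho_L$ on the circle for which
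$$m(L,z)=\int\frac{1+ze^{-i\theta}}{1-ze^{-i\theta}}\,d\rho_L(\theta)\qquad(z\in\D).$$
\end{Def}

A sequence $(G_i)$ of finite graphs \emph{Benjamini--Schramm converges} to $L$ if, for every $k$, the proportion of the vertices of $G_i$ whose $k$--ball is isomorphic to the $k$--ball of $L$ tends to $1$. In this case \eqref{herglotz} and Lemma~\ref{local} show that $\rho_{G_i}\to\rho_L$ weakly. Boxes and tori whose side lengths tend to infinity converge to $\Z^d$ in this sense.

\subsection{Inequalities for $R_v$}
We prove Theorem~\ref{inequality} in a form suitable for induction.

\begin{Prop}\label{ratio}
Let $G$ be a finite graph, $v\in V$ and $t\in[0,1]^V$. If $z\in\D^V$ and $|z_w|\leq t_w$ for all $w$, then
$$|R_v(z)|\leq R_v(t).$$
\end{Prop}

\begin{proof}
We use induction on $v(G)$. For fixed $G$ and $v$, we use a second induction on the number of vertices $w\neq v$ with $t_w<1$. If there is no such vertex, then the claim is Lemma~\ref{basic}(b).

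Otherwise, choose $w\neq v$ with $p:=t_w<1$. Fix all the variables except $z_v$ and $z_w$, and write
$$Z(G,z)=A+Bz_v+Cz_w+Dz_vz_w.$$
Let $A_0,B_0,C_0,D_0$ be the corresponding coefficients when the other variables take the values given by $t$. Put
$$R(s)=\frac{B+Ds}{A+Cs},\quad R_0(s)=\frac{B_0+D_0s}{A_0+C_0s},\quad k=\frac CA,\quad \kappa=\frac{C_0}{A_0}.$$
By Lemma~\ref{basic}(b), $A+Cs\neq0$ for $s\in\D$. We must show that $|R(s)|\leq R_0(p)$ for $|s|\leq p$.

The induction hypotheses supply three estimates:
\begin{equation}\label{three}
|R(0)|\leq R_0(0),\qquad |k|\leq\kappa,\qquad |R(s')|\leq R_0(1)\quad(s'\in\D).
\end{equation}
Indeed, by Lemma~\ref{basic}(a), $R(0)$ and $R_0(0)$ are the ratios of $v$ in $G-w$ at $z'$ and at $t'$, both multiplied by $a$ if $vw\in E$. Since $|z'_x|\leq t'_x$, the first estimate follows. The second follows in the same way from the ratio of $w$ in $G-v$. The third is the proposition for $G$ with $t_w$ replaced by $1$.

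The case $s=0$ is settled by \eqref{three} if $p=0$. If $p>0$, then by continuity we may assume $0<|s|<p$. Put
$$\lambda=\frac{p(1+\kappa)}{1+\kappa p}\in(0,1),$$
and define $s'$ by
$$\frac1{s'}=\frac\lambda s-(1-\lambda)k.$$
Then $s'\in\D$, because
$$\left|\frac\lambda s-(1-\lambda)k\right|>\frac\lambda p-(1-\lambda)\kappa=\frac{1+\kappa-(1-p)\kappa}{1+\kappa p}=1.$$
The definition of $s'$ says that $1/s'+k=\lambda(1/s+k)$. Together with the definition of $\lambda$, this gives
$$\frac{s}{1+ks}=\lambda\cdot\frac{s'}{1+ks'},\qquad \frac{p}{1+\kappa p}=\lambda\cdot\frac1{1+\kappa}.$$
On the other hand,
$$R(s)=R(0)+\frac{AD-BC}{A^2}\cdot\frac{s}{1+ks},$$
and the analogous formula holds for $R_0$. Hence we obtain two convex combinations with the \emph{same} weights:
$$R(s)=(1-\lambda)R(0)+\lambda R(s'),\qquad R_0(p)=(1-\lambda)R_0(0)+\lambda R_0(1).$$
By \eqref{three}, $|R(s)|\leq R_0(p)$.
\end{proof}

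\begin{proof}[Proof of Theorem~\ref{inequality}]
Let $q=|z_v|R_v(|z|)$, so that $0\leq q<1$. By Proposition~\ref{ratio}, $|z_vR_v(z)|\leq q$. The map $\zeta\mapsto\frac{1-\zeta}{1+\zeta}$ sends the disk $|\zeta|\leq q$ onto the disk whose diameter is the interval $[\frac{1-q}{1+q},\frac{1+q}{1-q}]$. By \eqref{mag}, the latter disk contains $\la\sigma_v\ra_z$, and $\frac{1-q}{1+q}=\la\sigma_v\ra_{|z|}$.
\end{proof}

The next corollary provides the margin in the two-vertex determinant.

\begin{Cor}\label{two}
Let $G$ be connected, let $u\neq v$, and let $z\in\overline{\D}^V$. Write
$$Z(G,z)=A+Bz_u+Cz_v+Dz_uz_v,$$
where $A,B,C,D$ do not depend on $z_u,z_v$, and define $\kappa$ by $\frac{1-\kappa}{1+\kappa}=\tau(u,v)$. Then $A\neq0$ and
$$|B|,|C|\leq\kappa|A|.$$
\end{Cor}

\begin{proof}
We have $A=Z_v^+$ and $C/A=R_v$, both evaluated at $z_u=0$. So $A\neq0$ by Lemma~\ref{basic}(c). Apply Proposition~\ref{ratio} with $t_u=0$ and all other $t_w=1$. By continuity, $|C/A|\leq C_0/A_0$, where the index $0$ refers to the values at $z=1$. By symmetry $A_0=D_0$ and $B_0=C_0$. Hence $\tau(u,v)=\frac{A_0-C_0}{A_0+C_0}$, that is, $C_0/A_0=\kappa$. The bound on $B$ follows by exchanging $u$ and $v$.
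\end{proof}

\section{Zeros of vertex-transitive graphs}\label{main}

We begin with finite graphs, where the role of the determinant is most visible.

\begin{proof}[Proof of Theorem~\ref{spacing}]
Suppose that $|z_w|=1$ for all $w$. Replacing $S$ by its complement gives $Z_u^-=\overline{Z_u^+}\prod_{w\neq u}z_w$. Since $Z_u^+\neq0$ by Lemma~\ref{basic}(c), we get $|R_u|=1$.

Fix $v\neq u$, use the notation of Corollary~\ref{two}, and put $P=\prod_{w\neq u,v}z_w$. The same symmetry gives $D=P\overline A$ and $B=P\overline C$. Therefore
$$AD-BC=P(|A|^2-|C|^2),\qquad B+Dz_v=Pz_v\overline{(A+Cz_v)}.$$
Since $R_u=(B+Dz_v)/(A+Cz_v)$, it follows that
$$\frac{z_v\partial_{z_v}R_u}{R_u}=\frac{z_v(AD-BC)}{(A+Cz_v)(B+Dz_v)}=\frac{|A|^2-|C|^2}{|A+Cz_v|^2}.$$
The right hand side lies between $\frac{|A|-|C|}{|A|+|C|}$ and the reciprocal of this number. By Corollary~\ref{two}, it therefore lies in $[\tau(u,v),\tau(u,v)^{-1}]$.

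Now set every $z_w$ equal to $e^{i\theta}$, and write $e^{i\theta}R_u(e^{i\theta})=e^{i\Phi(\theta)}$ with $\Phi$ real and smooth. Summing the above bounds over $v$, and using $\tau(u,u)=1$, we obtain
$$\sum_v\tau(u,v)\leq\Phi'(\theta)\leq\sum_v\tau(u,v)^{-1}.$$
We have $Z(G,e^{i\theta})=Z_u^+\cdot(1+e^{i\Phi(\theta)})$. So the zeros are simple, and $\Phi$ increases by exactly $2\pi$ from one zero to the next. This proves the first claim.

For the second claim, let $\varepsilon=\min(\delta/2,\tanh\beta)$. Join two distinct vertices $x,y$ in an auxiliary graph $H$ if $\tau(x,y)\geq\varepsilon$. By \eqref{griffiths}, $H$ contains $G$, so it is connected. Since $\tau\leq1$, at least $\delta N/2$ vertices $v$ satisfy $\tau(u,v)\geq\delta/2$. By vertex-transitivity, every closed neighborhood in $H$ thus has at least $\delta N/2$ elements. Taking every third vertex of a geodesic gives disjoint closed neighborhoods, so the diameter of $H$ is at most $6/\delta$. By \eqref{griffiths}, $\tau(u,v)\geq\varepsilon^{6/\delta}$ for all $v$, and the first claim applies.
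\end{proof}

We now turn to the main theorem. We abbreviate $m(L,z)$ to $m(z)$.

\begin{proof}[Proof of Theorem~\ref{density}]
Apply Theorem~\ref{inequality} in $\Lambda_n$ and let $n\to\infty$. The real part of $m$ is the Poisson integral of $\rho_L$, so for $0\leq r<1$ and every $\varphi$ we get
\begin{equation}\label{poisson}
m(r)\leq\int\frac{1-r^2}{|1-re^{i(\varphi-\theta)}|^2}\,d\rho_L(\theta)\leq\frac1{m(r)}.
\end{equation}
By Proposition~\ref{ratio} and \eqref{mag}, $m(r)$ is non-increasing in $r$. Thus $m(r)\geq m^*$.

\medskip
\noindent(a) Let $g_r(\varphi)$ be the middle term of \eqref{poisson}. Then $m^*\leq g_r\leq1/m^*$, and $g_r(\varphi)\frac{d\varphi}{2\pi}$ converges weakly to $\rho_L$ as $r\nearrow1$. Hence
$$m^*\frac{d\theta}{2\pi}\leq d\rho_L\leq\frac1{m^*}\frac{d\theta}{2\pi}$$
as measures, which gives the density and its bounds. If $g\geq c$ almost everywhere, then $m(r)=g_r(0)\geq c$ for all $r$, and so $m^*\geq c$. Therefore the essential infimum of $g$ is $m^*$.

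\medskip
\noindent(b) Let $I$ be an arc of length $\delta\leq1$ with center $\varphi$, and take $r=e^{-\delta}$. On $I$ the Poisson kernel in \eqref{poisson} is at least a constant multiple of $1/\delta$. Hence $\rho_L(I)=O(\delta/m(e^{-\delta}))$. Aizenman, Barsky and Fern\'andez \cite{ABF} proved that on $\Z^d$, at $\beta_c$, the magnetization in a small field $h>0$ is at least $ch^{1/3}$ for some $c>0$. Taking $h=\delta/2$ gives the claim.

\medskip
\noindent(c) Fix $n$ and a scalar $z\in\D$, and let $r=|z|$. We work in the graph $\Lambda_{n'}$ with $n'\geq n$, and put $f=\la\sigma_o\ra_z$.

First we bound $\la\sigma_o\sigma_v\ra_z$ for $v\in\Lambda_n$, $v\neq o$. Use Corollary~\ref{two} with $u=o$. By \eqref{griffiths}, $1-\kappa\geq\tau(o,v)\geq(\tanh\beta)^n$. Since $(A+Cz)/Z=(1+f)/2$, we have
$$\left|\frac AZ\right|\leq\frac{1+|f|}{2(1-\kappa)}.$$
As $\la\sigma_o\sigma_v\ra_z=1-2(B+C)z/Z$, it follows that
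\begin{equation}\label{pair}
|\la\sigma_o\sigma_v\ra_z|\leq3(1+|f|)(\coth\beta)^n.
\end{equation}
This bound is trivially true for $v=o$ as well.

Next, regard $f$ as a function of all the variables $z_v$. It has positive real part on the polydisk. Substitute $z_v=\frac{z+\epsilon_v\zeta}{1+\bar z\epsilon_v\zeta}$, where $|\epsilon_v|=1$, and apply Carath\'eodory's inequality at $\zeta=0$. For a suitable choice of the $\epsilon_v$ this gives
$$(1-r^2)\sum_v|\partial_{z_v}f|\leq2\re f.$$
The covariance of $\sigma_o$ and $\sigma_v$ equals $-2z_v\partial_{z_v}f$, so
\begin{equation}\label{ward}
\sum_v\big|\la\sigma_o\sigma_v\ra_z-\la\sigma_o\ra_z\la\sigma_v\ra_z\big|\leq\frac{2|f|}{1-r}.
\end{equation}

Keep only the terms with $v\in\Lambda_n$ in \eqref{ward}, insert \eqref{pair}, and let $n'\to\infty$. By vertex-transitivity each of these $\la\sigma_v\ra_z$ tends to $m(z)$. Therefore
$$v(\Lambda_n)\Big(|m(z)|^2-3(1+|m(z)|)(\coth\beta)^n\Big)\leq\frac{2|m(z)|}{1-r}.$$
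Suppose that $\rho_L(\{\theta\})=\alpha>0$. Then $(1-r)m(re^{i\theta})\to2\alpha$ as $r\nearrow1$. Multiplying the last inequality by $(1-r)^2$ and taking the limit gives $\alpha\leq1/v(\Lambda_n)$. Since $L$ is infinite and $n$ is arbitrary, this is a contradiction.
\end{proof}

\begin{Rem}
The proof of Proposition~\ref{ratio} never uses that the edges have the same weight. So Theorem~\ref{inequality} holds for arbitrary ferromagnetic pair interactions.
\end{Rem}

\section{Tori and the support of the Lee--Yang measure}\label{tori}

In this section $d$ is fixed, and a \emph{torus} is a product of $d$ cycles. For $n\geq3$, let $\mathcal T_n$ be the set of tori whose side lengths all lie in $[n,2n]$. We isolate the argument in a proposition, because it applies to matchings as well.

\begin{Prop}\label{abstract}
Let $\nu$ be a probability measure on $[0,\pi]$. For each torus $T$, let $\nu_T$ be the uniform measure on a multiset of $v(T)$ points of $[0,\pi]$. Suppose that
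$$\int\cos k\theta\,d\nu_T=\int\cos k\theta\,d\nu\qquad\text{for all }T\in\mathcal T_n\text{ and }0\leq k<n.$$
Then the following hold, with positive constants $c_1,c_2$ depending only on $d$.\\
(a) For $T\in\mathcal T_n$, the Hausdorff distance between $\supp\nu_T$ and $\supp\nu$ is at most $c_1(\log n)/n$.\\
(b) If $\theta\in\supp\nu$ and $0<\delta\leq1/2$, then $\nu([\theta-\delta,\theta+\delta])\geq c_2(\delta/\log(1/\delta))^d$.\\
(c) The support of $\nu$ is an interval.
\end{Prop}

\begin{proof}
We may assume that $n$ is large in terms of $d$. Put
$$q=\lceil\log(4(2n)^d)\rceil,\qquad \ell=\lfloor n/q\rfloor,\qquad \delta_n=\frac{e\pi}{\ell}=O\Big(\frac{\log n}n\Big),$$
and let
$$K(\theta)=\left(\frac{\sin(\ell\theta/2)}{\ell\sin(\theta/2)}\right)^{2q}.$$
This is an even trigonometric polynomial of degree less than $n$, with $0\leq K\leq1$ and $K(0)=1$. For $\delta_n\leq|\theta|\leq\pi$ we have
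$$K(\theta)\leq\Big(\frac{\pi}{\ell|\theta|}\Big)^{2q}\leq e^{-2q}\leq\frac1{4(2n)^d}.$$

Let $T\in\mathcal T_n$ and $\theta_0\in\supp\nu_T$. The cosine polynomial
$$F(\theta)=K(\theta-\theta_0)+K(\theta+\theta_0)$$
satisfies $0\leq F\leq2$ and $F(\theta_0)\geq1$. At the points of $[0,\pi]$ with $|\theta-\theta_0|\geq\delta_n$ it is at most $\frac12(2n)^{-d}$. Let $\nu'$ be either $\nu$ or $\nu_{T'}$ for some $T'\in\mathcal T_n$. Then $\int F\,d\nu'=\int F\,d\nu_T\geq(2n)^{-d}$, and hence
\begin{equation}\label{mass}
\nu'([\theta_0-\delta_n,\theta_0+\delta_n])\geq\frac1{4(2n)^d}.
\end{equation}

\medskip
\noindent(a) By \eqref{mass}, every point of $\supp\nu_T$ is within $\delta_n$ of $\supp\nu$. Also by \eqref{mass}, the supports belonging to two tori in $\mathcal T_n$ are at Hausdorff distance at most $\delta_n$.

Let $T_j$ be the torus with all side lengths equal to $2^jn$. Both $T_j$ and $T_{j+1}$ belong to $\mathcal T_{2^jn}$. So for every $j$, the set $\supp\nu_{T_j}$ lies within distance
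$$\delta_n+\sum_{i\geq0}\delta_{2^in}=O\Big(\frac{\log n}n\Big)$$
of $\supp\nu_T$. Since $\nu_{T_j}\to\nu$ weakly, the same holds for $\supp\nu$.

\medskip
\noindent(b) Take $n$ to be a sufficiently large constant multiple of $\delta^{-1}\log(1/\delta)$, so that $c_1(\log n)/n+\delta_n\leq\delta$. By (a), there is a point $\theta_0\in\supp\nu_T$ within $c_1(\log n)/n$ of $\theta$. Now apply \eqref{mass} with $\nu'=\nu$.

\medskip
\noindent(c) Suppose that the support is not an interval. Then there are $0<\theta_1<\theta_2<\pi$ such that $[\theta_1,\theta_2]$ is disjoint from $\supp\nu$ and
$$\alpha:=\nu([0,\theta_1])\in(0,1).$$
Choose a smooth even $2\pi$--periodic function $\phi(\theta)=\sum_{k\geq0}\phi_k\cos k\theta$ that equals $1$ on $[0,\theta_1]$ and $0$ on $[\theta_2,\pi]$. By (a), if $n$ is large and $T\in\mathcal T_n$, then $\supp\nu_T$ avoids $[\theta_1,\theta_2]$. So $v(T)\int\phi\,d\nu_T$ is an integer. Its distance from $v(T)\alpha$ is at most
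$$\varepsilon_n=2(2n)^d\sum_{k\geq n}|\phi_k|,$$
and $\varepsilon_n\to0$ because $\phi$ is smooth.

Apply this to the $2^d$ tori whose side lengths are $n$ or $n+1$. Since
$$\sum_{\eta\in\{0,1\}^d}(-1)^{d-\eta_1-\dots-\eta_d}\prod_{i=1}^d(n+\eta_i)=1,$$
the number $\alpha$ is within $2^d\varepsilon_n$ of an integer. Letting $n\to\infty$ contradicts $0<\alpha<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{support}]
Let $T\in\mathcal T_n$. A connected set of fewer than $n$ vertices of $T$ misses a coordinate hyperplane in each direction. So the connected sets of this size that contain a given vertex correspond bijectively to those of $\Z^d$, with the same induced graphs and the same degrees. By Lemma~\ref{local}, \eqref{herglotz} and vertex-transitivity, $\rho_T$ and $\rho_{\Z^d}$ have the same Fourier coefficients of order less than $n$.

Both measures are invariant under $\theta\mapsto-\theta$. Let $\nu_T$ and $\nu$ be their images under $\theta\mapsto|\theta|$, where $\theta\in(-\pi,\pi]$. These satisfy the hypothesis of Proposition~\ref{abstract}. Part (b) of that proposition gives the lower bound on the mass, and part (c) shows that $\supp\nu$ is an interval.

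If $v(T)$ is odd, then $Z(T,z)$ is a palindromic polynomial of odd degree, so it vanishes at $z=-1$. By part (a), $\pi\in\supp\nu$. Thus $\supp\nu=[\theta_c(\beta),\pi]$ for some $\theta_c(\beta)$, and $\theta_c(\beta)<\pi$ by Theorem~\ref{density}(c).

For a fixed torus, $\min\supp\nu_T$ is a continuous function of $\beta$. By part (a) these functions converge to $\theta_c$ uniformly in $\beta$. Hence $\theta_c$ is continuous. Theorem~\ref{density}(a) gives $\theta_c(\beta)=0$ for $\beta>\beta_c$, and by continuity also for $\beta=\beta_c$.

Finally, let $\beta<\beta_c$. By Ott's theorem \cite{Ott}, the pressure is analytic in $h$ near $h=0$. Its derivative is odd and real for real $h$, and it equals $m(\Z^d,e^{-2h})$ for $h>0$. Therefore $m(\Z^d,z)$ extends analytically to a neighborhood of $z=1$, and there it is purely imaginary on the unit circle. So the Poisson integral of $\rho_{\Z^d}$ tends to $0$ uniformly near $\theta=0$. This means that $\theta_c(\beta)>0$.
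\end{proof}

The \emph{matching measure} of a finite graph is the uniform measure on the zeros of its matching polynomial. The matching measure of $\Z^d$ is the weak limit of these measures along tori \cite{ACFK,ACH}.

\begin{Cor}\label{matching}
The support of the matching measure of $\Z^d$ is an interval.
\end{Cor}

\begin{proof}
By \cite{HL}, the zeros of the matching polynomial of a torus $T$ lie in $[-\omega,\omega]$, where $\omega=2\sqrt{2d-1}$. By Godsil's theorem \cite{God} and transitivity, the $k$-th moment of the matching measure of $T$ is the number of closed walks of length $k$ from the root in the tree of paths starting at a fixed vertex. Such walks involve only paths with at most $k/2+1$ vertices. For $T\in\mathcal T_n$ and $k<n$, this number is therefore the same as in $\Z^d$. Apply Proposition~\ref{abstract}(c) to the images of the measures under $x\mapsto\arccos(x/\omega)$.
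\end{proof}

\section{Degenerate graphs}\label{degenerate}

The condition $m^*>0$ cannot be removed from the bounds of Theorem~\ref{density}(a). For $L=\Z$, Lee and Yang \cite{LY} computed that the density is
$$g(\theta)=\frac{|\sin(\theta/2)|}{\sqrt{\sin^2(\theta/2)-a^2}}\qquad\text{for }|\sin(\theta/2)|>a,$$
and that it is zero elsewhere. So it is neither bounded nor bounded away from zero.

The connectedness of the support fails as soon as a periodic graph is allowed to have two kinds of vertices. Let $G^{(k)}$ be obtained from $G$ by attaching $k$ leaves to every vertex.

\begin{Prop}
Let $d\geq2$, $k\geq1$ and $0<\beta<\beta_c$, and let $(T_i)$ be tori whose side lengths tend to infinity. Then the Lee--Yang measures of the graphs $T_i^{(k)}$ converge, and the support of the limit consists of $k+1$ disjoint arcs.
\end{Prop}

\begin{proof}
A leaf contributes the factor $1+az$ if its neighbor has spin $+1$, and the factor $a+z$ otherwise. Hence
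$$Z(G^{(k)},z)=(1+az)^{k\cdot v(G)}Z(G,b(z)),\qquad b(z)=z\left(\frac{a+z}{1+az}\right)^k.$$
The Blaschke product $b$ restricts to a covering of the unit circle of degree $k+1$. So the zeros of $Z(G^{(k)},z)$ are exactly the preimages under $b$ of the zeros of $Z(G,z)$. It follows that the measures converge, and that the support of the limit is the preimage of $\supp\rho_{\Z^d}$. By Theorem~\ref{support}, $\supp\rho_{\Z^d}$ is a proper closed arc, and its preimage consists of $k+1$ disjoint arcs.
\end{proof}

Each of these arcs has mass $1/(k+1)$. This matches the proof of Proposition~\ref{abstract}(c): with $k+1$ vertices per unit cell, the integrality argument only forces the mass between two gaps to be a multiple of $1/(k+1)$.

\end{document}
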